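# Ferromagnetism of Dilute Hubbard Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-band Hubbard chain with nearest and next-nearest neighbour hopping, in the range of parameters where the band has two minima. For every on-site repulsion $U>0$, we prove that all ground states are fully spin polarized once the density $\rho$ is small, uniformly in the length of the chain. The ground state is then a ferromagnetic metal. We also show that the critical repulsion lies between two constant multiples of $\rho$. This establishes Müller-Hartmann's low density ferromagnetism in the lattice model itself, at positive density and for arbitrarily weak interaction. The result extends to nearly filled bands.

## 1 Introduction

Whether a spin-independent repulsion can polarize a partially filled band is the question for which the Hubbard model was introduced. A standard test case is the $t$–$t'$ chain,

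$$
-\sum_{x,\sigma}\left(t\,c^\dagger_{x\sigma}c_{x+1,\sigma}+t'\,c^\dagger_{x\sigma}c_{x+2,\sigma}+\text{h.c.}\right)+U\sum_x n_{x\uparrow}n_{x\downarrow},\tag{1}
$$

with $N$ electrons on $L$ sites, density $\rho=N/L$, and $U\geq0$.

For $t'=0$, the Lieb–Mattis theorem [1] excludes ferromagnetism. The classical positive results for Hubbard models concern special situations. Nagaoka's theorem [2] needs $U=\infty$ and a single hole. Mielke and Tasaki [3] need a flat band, and Tasaki's models with dispersive bands and finite $U$ [4] are insulators. Tanaka and Tasaki [5] obtained a ferromagnetic metal in a multi-band model, in the limit of infinite $U$ and infinite band gap. See [6] for a review and for further one-dimensional examples.

In 1995, Müller-Hartmann [7] proposed that (1) is ferromagnetic at low density when its dispersion

$$
-2t\cos k-2t'\cos2k\tag{2}
$$

has two minima. He replaced the two valleys by two separate Hubbard chains with a ferromagnetic exchange coupling, and showed that this auxiliary model is fully polarized at $U=\infty$. It is related to (1) through a formal continuum limit, in which the only parameter is $U/\rho$. Variational calculations, exact diagonalization and density matrix renormalization support the prediction, also at finite $U$ [8, 9, 10]. A recent discussion can be found in [11].

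To our knowledge, the prediction has not been proved for (1) at any positive density, even for $U=\infty$. The continuum limit cannot decide it. A ferromagnet has spin waves of arbitrarily low energy, so an error of order $L$ in the energy, however small its coefficient, leaves the total spin undetermined.

We prove the prediction by adapting the approach of Agerskov, Reuvers and Solovej [12] to the dilute one-dimensional Bose gas. Their work rests on the fact that any repulsion makes a dilute 1D gas nearly impenetrable. One can then order the particles, treat collisions with a two-body inequality, and compare what remains with a solvable model. We apply this idea to singlet pairs only, so that every error is proportional to the number of such pairs.

### 1.1 Main theorem

We consider (1) on $\Lambda=\{1,\dots,L\}$ with open boundary conditions.

**Assumptions on the hopping.** We assume $t'<0$ and $0<|t|<4|t'|$. We choose units with $t'=-1$ and write $t/2=\lambda=2\cos k_0$, where $k_0\in(0,\pi)$ and $k_0\neq\pi/2$.

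After adding a constant, (2) becomes $e(k)=(2\cos k-\lambda)^2$, which vanishes at $\pm k_0$. The corresponding hopping matrix $h$ on $\ell^2(\Lambda)$ is given by

$$
\langle f,hf\rangle=\|Af\|^2_{\ell^2(\mathbb Z)},\qquad (Af)(y)=f(y+1)+f(y-1)-\lambda f(y),\tag{3}
$$

where $f$ is extended by zero. Its eigenvalues are $0<\varepsilon_1\leq\dots\leq\varepsilon_L\leq16$. Up to a multiple of $N$, the Hamiltonian (1) equals

$$
H_N=\sum_{i=1}^Nh_i+U\sum_{1\leq i<j\leq N}\mathbf 1(x_i=x_j)\tag{4}
$$

on $\bigwedge^N(\ell^2(\Lambda)\otimes\mathbb C^2)$. We denote its lowest eigenvalue by $E(N)$.

A state is *polarized* if its total spin is $N/2$. The interaction vanishes on polarized states, so their lowest energy is $\varepsilon_1+\dots+\varepsilon_N$. Since the interaction is non-negative, the property that all ground states are polarized persists when $U$ is increased, up to and including $U=\infty$. Let $U_c(N,L)$ be the infimum of the $U\geq0$ with this property.

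**Theorem 1 (low density).** *There are constants $\rho_0,C_{\rm L},C_{\rm U}>0$, depending only on $t/t'$, such that for $3\leq N\leq\rho_0L$ and $\rho=N/L$,*

$$
C_{\rm L}\,\rho\leq U_c(N,L)\leq C_{\rm U}\,\rho.\tag{5}
$$

*More precisely, for $U\geq C_{\rm U}\rho$ every ground state has total spin $N/2$, and $E(N)=\varepsilon_1+\dots+\varepsilon_N$. For $U\leq C_{\rm L}\rho$, no ground state has total spin $N/2$.*

The upper bound follows from Proposition 4 in Section 2. The lower bound is Proposition 13 in Section 3.

**Remark 1.** For each fixed $U>0$, the theorem covers all densities $0<\rho<\min(\rho_0,U/C_{\rm U})$ in the thermodynamic limit. The ground state is then a free Fermi sea of one spin species in a partially filled dispersive band. The matrix $h$ is a rank two perturbation of a matrix with eigenvalues $e(\pi j/(L+1))$, $1\leq j\leq L$. By interlacing, the charge gap $E(N+1)+E(N-1)-2E(N)$ is $\mathcal O(1/L)$.

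**Remark 2.** The condition $t\neq0$ is necessary, because for $t=0$ the model splits into two chains to which [1] applies. We do not compute the constants in (5).

### 1.2 Proof strategy

The interaction enters through the following two-body inequality, proved in Appendix A. It takes the place of Dyson's lemma [13] in [12], with $a\approx1/U$ in the role of the size of the scattering length.

**Lemma 2 (Hardy inequality for a singlet pair).** *Let $a\geq1$ and $U\geq1/a$. There is $c>0$, depending only on $\lambda$, such that for all symmetric functions $f$ on $\Lambda^2$,*

$$
\big\langle f,\big(h_1+h_2+U\mathbf 1(x_1=x_2)\big)f\big\rangle\geq c\sum_{x_1,x_2}\frac{|f(x_1,x_2)|^2}{(a+|x_1-x_2|)^2}.\tag{6}
$$

Let $M$ be, roughly, the number of singlet pairs in the ground state at distance at most $1/\rho$. We show that $M=0$ in four steps.

1. By Lemma 2 and the eigenvalue equation, the number of singlet pairs within distance $R$ is at most $C(\rho R)^{2+2\alpha}M$, for some $\alpha>0$ and all $a\leq R\leq1/\rho$.
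2. We order the electrons and separate their positions from their spins. This compares (4) with free spinless fermions, at a cost that involves only close singlet pairs. As a result, the number $X$ of excitations of the spinless Fermi sea is at most $C(\rho a)^{2\alpha}M$.
3. In a Fermi sea with two valleys, neighbouring fermions are within distance $R$ with probability of order $\rho R$. The Pauli principle does not separate particles in different valleys. By step 1, singlet pairs meet much less often than this, so the number $B$ of singlets between neighbouring electrons is a small fraction of $M$.
4. A singlet between two electrons requires a singlet on one of the bonds between them. Up to doubly occupied sites, this gives $M\leq C(B+X)$.

For small $\rho a$, these estimates combine to

$$
M\leq\tfrac12M.\tag{7}
$$

Since there is no error proportional to the volume, we do not need to localize into small boxes.

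The separation of positions and spins goes back to Girardeau [14] and to Ogata and Shiba [15]. For dilute Fermi gases with one valley it leads to an antiferromagnetic spin chain [16]. The observation that collisions between valleys select the polarized state is Müller-Hartmann's [7]. Step 1 uses weighted energy identities in the manner of Agmon [17].

### 1.3 Nearly filled bands

The transformation $c_{x\sigma}\mapsto c^\dagger_{x\sigma}$ reverses the signs of $t$ and $t'$ and replaces $N$ by $2L-N$. It preserves the total spin, and it changes the interaction by a function of $N$. Theorem 1 therefore has the following consequence, which includes the chain of triangles $t'=t>0$.

**Corollary 3 (nearly filled bands).** *Let $t'=1$ and $0<|t|<4$. Suppose $3\leq2L-N\leq\rho_0L$, and write $\rho=2-N/L$. For $U\geq C_{\rm U}\rho$, all ground states of (1) have the maximal spin $L-N/2$. For $U\leq C_{\rm L}\rho$, none of them does.*

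### 1.4 Open problems

1. **The critical coupling.** The scaling argument in [7] suggests that $U_c/\rho$ converges when first $L\to\infty$ and then $\rho\to0$. Theorem 1 only confines it to a compact subset of $(0,\infty)$.
2. **A single minimum.** Numerical results [9] indicate ferromagnetism also for $-|t|/4<t'<0$. Step 3 above fails in that case.

## 2 Upper bound in Theorem 1

It is convenient to fix a chemical potential $\mu=\kappa^2$, where $\kappa$ will be of the order of $\rho$.

**Proposition 4 (Upper bound in Theorem 1).** *There are $\kappa_0,C_*>0$, depending only on $\lambda$, with the following property. Suppose $\mu=\kappa^2\geq\varepsilon_3$, $0<\kappa\leq\kappa_0$ and $U\geq C_*\kappa$. If $N$ minimizes $E(N)-\mu N$ over $0\leq N\leq2L$, then all ground states of $H_N$ are polarized.*

Throughout this section, $\mu=\kappa^2\geq\varepsilon_3$ is small, $N\geq2$ is such a minimizer, and $\Psi$ is a normalized ground state of $H_N$. The cases $N=0,1$ are trivial. We let $a\geq1$ be an integer, fixed in Section 2.6, with $U\geq1/a$ and $\kappa a\leq1/2$.

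The constants $c,C>0$ depend only on $\lambda$, and any further dependence is shown by subscripts. No constant depends on $L$, $N$, $U$, $a$ or $\kappa$.

Let $P_{ij}=\frac14-\mathbf S_i\cdot\mathbf S_j$ be the singlet projection of electrons $i$ and $j$. Define

$$
m(R)=\sum_{i<j}\big\langle\Psi,\mathbf 1(|x_i-x_j|\leq R)P_{ij}\Psi\big\rangle,\qquad M=\sum_{i<j}\big\langle\Psi,(1+\kappa|x_i-x_j|)^{-6}P_{ij}\Psi\big\rangle.\tag{8}
$$

Then $\Psi$ is polarized if and only if $M=0$. After some preparation in Section 2.1, the four steps of Section 1.2 are carried out in Sections 2.2–2.5.

### 2.1 The hopping matrix: preparatory facts

The next two lemmas are proved in Appendix A. We write $\delta_y$ for the unit vector at $y$, with $\delta_y=0$ if $y\notin\Lambda$. For an interval $J\subset\Lambda$, let $\Gamma_J$ be the projection onto the span of the two functions $\mathbf 1_J(y)e^{\pm ik_0y}$.

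**Lemma 5.**

*(a) We have $\|f\|_\infty^2\leq C\|f\|\|Af\|$, and $\|\mathbf 1(h\leq E)\delta_y\|^2\leq C\sqrt E$ for all $E\geq0$.*

*(b) We have $c(j/L)^2\leq\varepsilon_j\leq C(j/L)^2$, and $\varepsilon_1\leq\frac34\varepsilon_3$ for large $L$. Every interval of $R$ sites supports a normalized function $g$ with $\|Ag\|\leq C/R$.*

*(c) If $J$ has $r\geq2$ sites, then $\|\Gamma_J\delta_y\|^2\leq C/r$ and $\|(\mathbf 1_J-\Gamma_J)f\|^2\leq Cr^2\sum_{y\in J}|Af(y)|^2$.*

In particular, $\mu\geq\varepsilon_3$ implies $\kappa L\geq c$. Define

$$
\Pi=\mathbf 1(h\leq2\mu),\qquad\Pi_+=1-\Pi,\qquad\Pi_-=\mathbf 1(h\leq3\mu/4).\tag{9}
$$

For $0<\tau<1$, let $\Lambda_\tau=\{x\in\Lambda:2\tau/\kappa\leq x\leq L-2\tau/\kappa\}$.

**Lemma 6.**

*(a) If $\kappa$ is small depending on $\tau$, then for every $x\in\Lambda_\tau$ the matrix $G_x=\big(\kappa^{-1}\langle\delta_{x+i},\Pi_-\delta_{x+j}\rangle\big)_{i,j=0,1}$ satisfies $G_x\geq c\tau^2$.*

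*(b) If $J$ has $r\geq2$ sites and $y\in J$, then $\|\Pi(1-\Gamma_J)\delta_y\|^2\leq C\kappa^3r^2$.*

*(c) Let $\ell\geq1$ and $\zeta>0$, and let $\kappa$ be small depending on $\tau,\ell,\zeta$. For $x\in\Lambda_\tau$ and $y\in\Lambda$ with $|y-x|\leq2\ell/\kappa$, there is a function $\varphi$ supported in $(x,x+\tau/\kappa)$ with*

$$
\|\varphi\|^2\leq C_{\tau,\ell,\zeta}\,\kappa,\qquad\|\Pi(\delta_y-\varphi)\|^2\leq\zeta^2\kappa.
$$

*The same holds with support in $(x-\tau/\kappa,x)$.*

Part (a) expresses the presence of two valleys. Part (c) says that a low-energy function can be extrapolated across $x$ from either side.

### 2.2 Estimating the number of close singlet pairs

Set $F=\binom N2^{1/2}P_{12}\Psi$. We view $F$ as a function of $(x_1,x_2)$ with values in the Hilbert space of all other variables. It is symmetric in $(x_1,x_2)$. With $r=|x_1-x_2|$ and sums over $\Lambda^2$, we have $m(R)=\sum_{r\leq R}\|F\|^2$ and $M=\sum(1+\kappa r)^{-6}\|F\|^2$. We write $A_1$ for $A$ acting on $x_1$.

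**Lemma 7.** *There is $\alpha\in(0,1]$, depending only on $\lambda$, such that*

$$
m(R)\leq C(\kappa R)^{2+2\alpha}(1+\kappa R)^6M\qquad\text{for all }R\geq a.\tag{10}
$$

*Moreover,*

$$
\sum(1+\kappa r)^{-6}\|A_1F\|^2\leq C\kappa^2M.\tag{11}
$$

*Proof.* Consider (4) on the full tensor product. It commutes with $P_{12}$, so $H_NF=E(N)F$. On functions that are antisymmetric in particles $3,\dots,N$, positivity of the interaction gives $H_N\geq H_2+E(N-2)$, where $H_2$ acts on the first two particles. Minimality of $N$ gives $E(N)-E(N-2)\leq2\mu$. Hence, for any real weight $w=w(r)$,

$$
\langle wF,(H_2-2\mu)wF\rangle\leq\langle wF,(H_N-E(N))wF\rangle=\tfrac12\big\langle F,[w,[h_1+h_2,w]]F\big\rangle.
$$

The matrix elements of the double commutator are those of $h_1+h_2$ multiplied by $-(w(r)-w(r'))^2$, where $|r-r'|\leq2$.

Take $w(r)=(a+r)^{-\alpha}(1+\kappa r)^{-3}$ with $0\leq\alpha\leq1$. For $|r-r'|\leq2$ we have $|w(r)-w(r')|\leq C\big(\alpha(a+r)^{-1}+\kappa\big)w(r)$. By the Cauchy–Schwarz inequality,

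$$
\langle wF,H_2wF\rangle\leq C\sum\left(\frac{\alpha^2}{(a+r)^2}+\kappa^2\right)w^2\|F\|^2.\tag{12}
$$

For $\alpha=0$ this gives $\|A_1wF\|^2\leq C\kappa^2M$. The commutator $[A_1,w]F$ obeys the same bound, which proves (11).

Now apply Lemma 2 to the components of $wF$. Fix $\alpha>0$ so small that the first term on the right of (12) can be absorbed. This gives

$$
\sum\frac{w^2\|F\|^2}{(a+r)^2}\leq C_1\kappa^2\sum w^2\|F\|^2.
$$

The terms on the right with $2C_1\kappa^2(a+r)^2\leq1$ can be absorbed on the left. In the other terms, $(a+r)^{-2\alpha}\leq C\kappa^{2\alpha}$. Therefore

$$
\sum(a+r)^{-2-2\alpha}(1+\kappa r)^{-6}\|F\|^2\leq C\kappa^{2+2\alpha}M.
$$

Restricting the sum to $r\leq R$ proves (10). ∎

### 2.3 Reduction to spinless fermions

Let $\mathcal F$ be the Fock space of spinless fermions on $\Lambda$, with annihilation and creation operators $b(f)$ and $b^\dagger(f)$. Both have norm $\|f\|$. The electronic Fock space has the orthonormal basis

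$$
c^\dagger_{x_1\sigma_1}\cdots c^\dagger_{x_n\sigma_n}\prod_{z\in Z}c^\dagger_{z\uparrow}c^\dagger_{z\downarrow}|0\rangle,
$$

where $x_1<\dots<x_n$ are the singly occupied sites and $Z$ is the set of doubly occupied sites. We map this vector to $b^\dagger(\delta_{x_1})\cdots b^\dagger(\delta_{x_n})|0\rangle\otimes|\sigma_1\dots\sigma_n\rangle$ in the summand $(n,Z)$ of

$$
\mathcal K=\bigoplus_{n,Z}\mathcal F\otimes(\mathbb C^2)^{\otimes n}.
$$

This defines an isometry $V$, and we set $\Phi=V\Psi$. The operators $b,b^\dagger$ act on the factor $\mathcal F$ only. They change neither $(n,Z)$ nor the spin chain.

For a one-body operator $K$, we write $\mathrm d\Gamma(K)$ for its second quantization for electrons, and $\mathrm d\Gamma_0(K)$ for the one on $\mathcal F$.

For an interval $I$, let $Q_I$ be the projection onto the states in which the electrons in $I$ do not have maximal total spin. For $\nu$ spins with total spin $S$, we have $2\sum_{i<j}P_{ij}=\frac\nu2(\frac\nu2+1)-S(S+1)$, and this is at least $\nu$ if $S<\nu/2$. If $n_I$ is the number of electrons in $I$, it follows that

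$$
n_IQ_I\leq2\sum_{i<j}\mathbf 1(x_i,x_j\in I)P_{ij}.\tag{13}
$$

**Lemma 8.** *Let $K$ be a Hermitian matrix on $\ell^2(\Lambda)$ with $K(x,y)=0$ for $|x-y|>R$, where $R\geq1$ is an integer. Then*

$$
\big|\langle\Psi,\mathrm d\Gamma(K)\Psi\rangle-\langle\Phi,\mathrm d\Gamma_0(K)\Phi\rangle\big|\leq16\|K\|\,m(2R).
$$

*Proof.* Suppose first that $K=\mathbf 1_IK\mathbf 1_I$ for an interval $I$. A state in $\ker Q_I$ has no doubly occupied site in $I$, and it is symmetric in the spins in $I$. On such a state, a hop within $I$ onto an occupied site gives zero. A hop onto an empty site gives the same sign as for spinless fermions, together with a permutation of the spins in $I$, which acts trivially.

Thus the Hermitian operator $W=\mathrm d\Gamma(K)-V^*\mathrm d\Gamma_0(K)V$ vanishes on $\ker Q_I$. It follows that $W=Q_IWQ_I$, and so $\pm W\leq2\|K\|n_IQ_I$.

In general, divide $\Lambda$ into consecutive intervals $I_k$ of $R$ sites, the last one possibly shorter. Then

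$$
K=\sum_k\left(\mathbf 1_{I_k\cup I_{k+1}}K\mathbf 1_{I_k\cup I_{k+1}}-\mathbf 1_{I_{k+1}}K\mathbf 1_{I_{k+1}}\right).
$$

Each term has norm at most $2\|K\|$, and each pair of sites lies in at most two of the sets $I_k\cup I_{k+1}$. The claim follows from (13). ∎

We count the particles well above the Fermi level and the holes well below it by

$$
X=\sum_{y\in\Lambda}\left(\|b(\Pi_+\delta_y)\Phi\|^2+\|b^\dagger(\Pi_-\delta_y)\Phi\|^2\right).\tag{14}
$$

**Lemma 9.** *We have $X\leq C(\kappa a)^{2\alpha}M$.*

*Proof.* Fix a smooth non-decreasing function $\chi$ on $[0,\infty)$ with $\chi(u)\leq u$, which equals $u$ on $[0,1]$ and is constant on $[3,\infty)$. Set

$$
K=a^{-2}\chi(a^2h)-\mu\leq h-\mu,\qquad\Omega=\sum_j\min(\varepsilon_j-\mu,0).
$$

Since $2\mu\leq a^{-2}$, we have $K=h-\mu$ on the range of $\Pi$, and $K\geq\mu$ on the range of $\Pi_+$. Hence $\langle\Phi,\mathrm d\Gamma_0(K)\Phi\rangle\geq\Omega+\mu X/4$. Using a polarized Fermi sea as a trial state, we also have $\langle\Psi,\mathrm d\Gamma(K)\Psi\rangle\leq E(N)-\mu N\leq\Omega$. Therefore

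$$
\mu X/4\leq\langle\Phi,\mathrm d\Gamma_0(K)\Phi\rangle-\langle\Psi,\mathrm d\Gamma(K)\Psi\rangle.
$$

To apply Lemma 8, we decompose $K$ into matrices of finite range. Write $h=8(1-\cos\vartheta)$ by functional calculus. The function $\vartheta\mapsto\chi(8a^2(1-\cos\vartheta))$ is even and periodic. For $p\geq1$, its $p$-th derivative on $[-\pi,\pi]$ is bounded by $C_pa^p$ and supported in $|\vartheta|\leq C/a$. Its $n$-th Fourier coefficient is therefore at most $Ca^{12}n^{-13}$, and truncating the Fourier series at degree $d$ gives a uniform error $C(a/d)^{12}$.

The operator $\cos n\vartheta$ is a polynomial of degree $n$ in $h$, so it has range $2n$. Taking differences of the truncations at $d=2^ka$, we obtain $K=\sum_{k\geq0}K_k$, where $K_k$ has range $2^{k+1}a$ and $\|K_k\|\leq Ca^{-2}2^{-12k}$. Lemma 8 and (10) now give

$$
\mu X\leq C\sum_{k\geq0}a^{-2}2^{-12k}m(2^{k+2}a)\leq C\kappa^2(\kappa a)^{2\alpha}M.\qquad∎
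$$

### 2.4 Estimating the number of singlet bonds

On the summand $(n,Z)$, let $P_k$ be the singlet projection of spins $k$ and $k+1$ of the chain. We set $P_k=0$ unless $1\leq k\leq n-1$. The number of singlet bonds is

$$
B=\sum_k\|P_k\Phi\|^2.
$$

The $P_k$ commute with $b$ and $b^\dagger$, but the position of bond $k$ depends on the configuration. To keep track of it, let $N_I$ be the number of spinless fermions in $I$, and let $N_{<x}$ be their number strictly to the left of $x$. For $j\in\mathbb Z$, define the projection

$$
\mathsf P_j^x=\sum_k\mathbf 1(N_{<x}=k-j)P_k.
$$

For a family $\Theta=(\Theta_x)_{x\in\Lambda}$ of vectors in $\mathcal K$, we use the seminorms

$$
\|\Theta\|_j^2=\kappa\sum_{x\in\Lambda}\|\mathsf P_j^x\Theta_x\|^2,\qquad\|\Theta\|_*=\max_j\|\Theta\|_j.\tag{15}
$$

We regard $\Phi$ as a constant family and put $T=\|\Phi\|_*^2$. For a family of functions $f=(f_x)$, the notation $b(f)\Theta$ means the family $(b(f_x)\Theta_x)$.

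We need three rules. First, split $f_x=f_x^<+f_x^\geq$ into its parts on $y<x$ and on $y\geq x$. Then

$$
\mathsf P_j^xb(f_x)=b(f_x^<)\mathsf P_{j-1}^x+b(f_x^\geq)\mathsf P_j^x,\qquad\mathsf P_j^xb^\dagger(f_x)=b^\dagger(f_x^<)\mathsf P_{j+1}^x+b^\dagger(f_x^\geq)\mathsf P_j^x.\tag{16}
$$

Second, (16) implies

$$
\|b(f)\Theta\|_*,\ \|b^\dagger(f)\Theta\|_*\leq2\sup_x\|f_x\|\,\|\Theta\|_*.\tag{17}
$$

Third, dropping the projections in (15) gives

$$
\|b(\Pi_+f)\Phi\|_*^2+\|b^\dagger(\Pi_-f)\Phi\|_*^2\leq\kappa\,\Big\|\sum_x|f_x\rangle\langle f_x|\Big\|\,X.\tag{18}
$$

The operator norm in (18) is at most $1$ if $f_x=\delta_{x+u}$ for a fixed $u$. It is at most $(2R+1)\sup_x\|f_x\|^2$ if each $f_x$ is supported within distance $R$ of $x$.

Long empty intervals create holes in the Fermi sea, and we detect them as follows. For $\ell\geq1$, let $R=\lceil\ell/\kappa\rceil$ and $I_x=[x-R,x)$. If $I_x\subset\Lambda$, let $g_x$ be the function on $I_x$ from Lemma 5(b). Otherwise, let $g_x=0$. Since $\|(1-\Pi_-)g_x\|\leq C\kappa^{-1}\|Ag_x\|\leq C/\ell$, the rules (17) and (18) give

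$$
\|b^\dagger(g)\Phi\|_*^2\leq C\ell^{-2}T+C\ell X.\tag{19}
$$

The same construction and bound apply to the intervals $[x,x+R)$.

**Lemma 10.** *We have $T\leq C(B+X)$.*

*Proof.* Let $\mathsf E_x=\mathbf 1(N_{I_x}=0)$ if $I_x\subset\Lambda$, and $\mathsf E_x=0$ otherwise. This projection commutes with $\mathsf P_j^x$.

Fix a configuration and integers $j,k$. At most $R$ sites $x$ satisfy both $N_{<x}=k-j$ and $\mathsf E_x=0$. Indeed, such a site lies in $(x_{k-j},x_{k-j}+R]$, where $x_0=0$. Hence

$$
\kappa\sum_x\|(1-\mathsf E_x)\mathsf P_j^x\Phi\|^2\leq\kappa RB.
$$

On the other hand, $\mathsf E_x\leq b(g_x)b^\dagger(g_x)$, so (16) gives $\|\mathsf E_x\mathsf P_j^x\Phi\|\leq\|\mathsf P_{j-1}^xb^\dagger(g_x)\Phi\|$. By (19),

$$
T\leq2\ell B+C\ell^{-2}T+C\ell X.
$$

Choosing $\ell$ to be a large constant proves the lemma. ∎

The next lemma is step 3 of Section 1.2.

**Lemma 11.** *For $0<\tau<1$ there is $\beta_\tau\in(0,\tau]$ such that, for $0<\beta\leq\beta_\tau$ and $\kappa$ small depending on $\tau$ and $\beta$,*

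$$
B\leq2m(6\tau/\kappa)+C_\tau\beta^{-1}m(\beta/\kappa)+C_{\tau,\beta}X.
$$

*Proof.* Let $\Phi^\tau_x=\mathbf 1(x\in\Lambda_\tau)\Phi$. We have $N_{<x}=k$ exactly when $x_k<x\leq x_{k+1}$. If $x_{k+1}-x_k>6\tau/\kappa$, then at least $\tau/\kappa$ such sites belong to $\Lambda_\tau$. Shorter singlet bonds are counted by $m(6\tau/\kappa)$. Thus

$$
B\leq m(6\tau/\kappa)+\tau^{-1}\|\Phi^\tau\|_0^2.\tag{20}
$$

For $i=0,1$, define the families $f_i=\kappa^{-1/2}\Pi\delta_{x+i}$ and $f_i^-=\kappa^{-1/2}\Pi_-\delta_{x+i}$. Their norms are bounded by Lemma 5(a). The family

$$
\Theta=b(f_0)b(f_1)\Phi^\tau
$$

is the amplitude for two low-energy fermions to meet at $x$. By (17), $\|\Theta\|_*^2\leq CT$.

*1. Recovering $\Phi$ from $\Theta$.* We have $\langle f_i,f_j^-\rangle=(G_x)_{ij}$. Anticommuting the creation operators to the right gives

$$
b^\dagger(f_1^-)b^\dagger(f_0^-)b(f_0)b(f_1)=\det G_x+Y_0\,b^\dagger(f_0^-)+Y_1\,b^\dagger(f_1^-),
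$$

where $Y_0=b^\dagger(f_1^-)b(f_0)b(f_1)$ and $Y_1=(G_x)_{10}\,b(f_0)-(G_x)_{00}\,b(f_1)$.

Apply this identity to $\Phi^\tau$ and take the seminorm $\|\cdot\|_0$. We use (16) on the left, Lemma 6(a) for the determinant, and (17) and (18) for the last two terms. The result is

$$
\|\Phi^\tau\|_0^2\leq C_\tau\left(\|\Theta\|_0^2+\|\Theta\|_1^2+\|\Theta\|_2^2+X\right).\tag{21}
$$

*2. Estimating $\|\Theta\|_1$.* In this term, the two fermions that meet are the ones that form the singlet. Let $r=\lfloor\beta/\kappa\rfloor$, $J=[x,x+r)$ and $\varphi_i=\kappa^{-1/2}\Gamma_J\delta_{x+i}$. Lemmas 5(c) and 6(b) give $\|\varphi_i\|^2\leq C/\beta$ and $\|f_i-\Pi\varphi_i\|\leq C\beta$. Moreover,

$$
b(\varphi_0)b(\varphi_1)-b(\Pi\varphi_0)b(\Pi\varphi_1)=b(\varphi_0)b(\Pi_+\varphi_1)-b(\Pi\varphi_1)b(\Pi_+\varphi_0).
$$

So (17) and (18) imply

$$
\|\Theta-b(\varphi_0)b(\varphi_1)\Phi^\tau\|_*^2\leq C\beta^2T+C_\beta X.
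$$

The operator $b(\varphi_0)b(\varphi_1)$ commutes with $\mathsf P_1^x$, has norm at most $C/\beta$, and vanishes unless $N_J\geq2$. If $N_{<x}=k-1$ and $N_J\geq2$, then $x\leq x_k<x_{k+1}<x+r$. For a given configuration and a given $k$, this holds for at most $r$ sites $x$. Hence $\|b(\varphi_0)b(\varphi_1)\Phi^\tau\|_1^2\leq C\beta^{-2}\kappa r\,m(r)$, and

$$
\|\Theta\|_1^2\leq C\beta^{-1}m(\beta/\kappa)+C\beta^2T+C_\beta X.\tag{22}
$$

*3. Estimating $\|\Theta\|_0$ and $\|\Theta\|_2$.* We claim that for every $\eta>0$, and for $\kappa$ small depending on $\tau$ and $\eta$,

$$
\|\Theta\|_0^2+\|\Theta\|_2^2\leq\eta T+C_{\tau,\eta}\left(\|\Theta\|_1^2+X\right).\tag{23}
$$

The idea is to move a third fermion across $x$, which shifts the label of the bond by one.

Take $R$, $I_x$ and $g_x$ as in (19). On the range of $\mathsf P_0^x$ we have

$$
N_{I_x}+b(g_x)b^\dagger(g_x)\geq1.
$$

If $I_x\subset\Lambda$, this follows from $b^\dagger(g_x)b(g_x)\leq N_{I_x}$. Otherwise $N_{I_x}=N_{<x}$, which is at least $1$ on that range because $P_0=0$. Together with (16), we obtain

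$$
\|\Theta\|_0^2\leq\sum_{u=1}^R\|b(\delta_{x-u})\Theta\|_1^2+\|b^\dagger(g)\Theta\|_*^2.\tag{24}
$$

By Lemma 5(a), $|\langle f_i,g_x\rangle|\leq\kappa^{-1/2}\|\Pi g_x\|_\infty\leq C\ell^{-1/2}$. We anticommute $b^\dagger(g)$ through $b(f_0)b(f_1)$ and use (17) and (19). This bounds the last term in (24) by $C\ell^{-1}T+C\ell X$.

For $y=x-u\in\Lambda$, take $\varphi$ from Lemma 6(c), supported to the right of $x$, and write

$$
\delta_y=\varphi+\Pi(\delta_y-\varphi)+\Pi_+(\delta_y-\varphi).
$$

The operator $b(\varphi)$ commutes with $\mathsf P_1^x$. For the second term we use (17). For the third, we commute the annihilation operator through $b(f_0)b(f_1)$ and apply (18) to $\delta_y$ and $\varphi$ separately. This gives

$$
\|b(\delta_{x-u})\Theta\|_1^2\leq C\zeta^2\kappa T+C_{\tau,\ell,\zeta}\,\kappa\left(\|\Theta\|_1^2+X\right).
$$

There are $R\leq2\ell/\kappa$ such terms, so the total coefficient of $T$ in (24) is at most $C(\ell^{-1}+\ell\zeta^2)$. We make it smaller than $\eta/2$ by choosing first $\ell$ and then $\zeta$.

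For $\|\Theta\|_2$, we use the intervals $[x,x+R)$ and take $\varphi$ supported to the left of $x$. In the summand $(n,Z)$, the vector $\Theta_x$ contains $n-2$ fermions, and $\mathsf P_2^x$ forces $N_{<x}\leq n-3$. So there is at least one fermion in $[x,L]$, as needed when the interval meets the boundary. By (16), $b(\delta_y)$ commutes with $\mathsf P_2^x$ for $y\geq x$, while $\mathsf P_2^xb(\varphi)=b(\varphi)\mathsf P_1^x$. The remaining estimates are unchanged, and (23) follows.

*4. Conclusion.* Combining (20)–(23), we find

$$
B\leq m(6\tau/\kappa)+\left(C_\tau\eta+C_{\tau,\eta}\beta^2\right)T+C_{\tau,\eta}\beta^{-1}m(\beta/\kappa)+C_{\tau,\eta,\beta}X.
$$

By Lemma 10, we can choose $\eta$ and then $\beta_\tau$, both depending only on $\tau$, so that the second term is at most $(B+X)/2$. This proves the lemma. ∎

### 2.5 From bonds to pairs

**Lemma 12.** *We have $M\leq C(B+X+m(0))$.*

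*Proof.* We first show that for all integers $R\geq1$,

$$
q(R):=\kappa\sum_{x\in\mathbb Z}\big\langle\Psi,Q_{[x,x+R)\cap\Lambda}\Psi\big\rangle\leq C(1+\kappa R)^3\big(B+X+m(0)\big).\tag{25}
$$

Let $Q[i,j]$ be the projection onto the orthogonal complement of the spin chain states that are symmetric in the spins with labels in $[i,j]\cap[1,n]$. It increases with the interval $[i,j]$.

The transposition of two spins $i<j$ is a product of the adjacent transpositions between them, each used at most twice. By the triangle and Cauchy–Schwarz inequalities, their singlet projection is at most $4(j-i)\sum_{k=i}^{j-1}P_k$. With the spin identity used for (13), this gives

$$
Q[i,j]\leq4(j-i+1)^2\sum_{k=i}^{j-1}P_k.\tag{26}
$$

It remains to control the prefactor when an interval contains many particles.

Let $I=[x,x+R)\cap\Lambda$ be non-empty. Let $l$ and $l'$ be the numbers of spinless fermions to the left and to the right of $I$, and put $\nu=n-l-l'$. On vectors with at most $n$ fermions, define

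$$
O_p=(1+\nu)^{-p}\,Q[l+1-p,\,l+\nu+p],\qquad O_p'=(1+\nu)^{-1}O_p,\qquad p=0,1,2.
$$

These operators lie between $0$ and $1$, and they commute with $b(\delta_y)$ for $y\in I$. On $\Phi$ we have $\nu=N_I$, so

$$
\langle\Phi,O_p\Phi\rangle=\langle\Phi,O_p'\Phi\rangle+\sum_{y\in I}\big\|(O_p')^{1/2}b(\delta_y)\Phi\big\|^2.
$$

Write $\delta_y=\Pi_+\delta_y+\Pi\delta_y$, and split $\Pi\delta_y$ into its parts to the left of $I$, in $I$, and to the right of $I$. Moving $O_p'$ through the corresponding annihilation operators replaces $(l,\nu)$ by $(l-1,\nu+1)$, $(l,\nu)$ and $(l,\nu+1)$, respectively. For $p=0,1$, each of the three resulting operators is at most $O_{p+1}$. Since $\|\Pi\delta_y\|^2\leq C\kappa$, we obtain

$$
\langle\Phi,O_p\Phi\rangle\leq4\sum_{y\in I}\|b(\Pi_+\delta_y)\Phi\|^2+C(1+\kappa R)\langle\Phi,O_{p+1}\Phi\rangle.\tag{27}
$$

By (26), $O_2\leq C\sum_{k=l-1}^{l+\nu+1}P_k$. The terms with $k=l-1$, $k=l$ and $k=l+\nu+1$ are $\mathsf P_{-1}^x$, $\mathsf P_0^x$ and $\mathsf P_1^{x+R}$; each of them vanishes if its site lies outside $\Lambda$. In all other terms, $x_k\in I$. Summing over $x$ gives

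$$
\kappa\sum_x\langle\Phi,O_2\Phi\rangle\leq C(T+\kappa RB).
$$

Finally, $Q_I$ is at most $V^*O_0V$ plus the number of doubly occupied sites in $I$. The expected total number of doubly occupied sites is $m(0)$. Using (27) twice and then Lemma 10 proves (25).

We now bound $M$ in terms of $q$. Let $s>0$ be a small constant and $r=\lceil s/\kappa\rceil$. Since $\kappa L\geq c$, we can divide $\Lambda$ into consecutive intervals $J_i$ with between $r$ and $2r$ sites. The weight in (8) varies by a bounded factor on each $J_i\times J_j$, uniformly for $s\leq1$. Apply Lemma 5(c) to both variables of $F$, and use (11) and the symmetry of $F$. This gives

$$
M\leq C_s\sum_{i,j}(1+|i-j|)^{-6}\|(\Gamma_{J_i}\otimes\Gamma_{J_j})F\|^2+Cs^2M.
$$

Fix $s$ so that the last term is at most $M/2$.

Twice the squared norm in this sum is the expectation in $\Psi$ of $\sum_{k\neq k'}\Gamma_{J_i}^{(k)}\Gamma_{J_j}^{(k')}P_{kk'}$, where $k,k'$ run over the electrons. By the Pauli principle, this non-negative operator is at most $\mathrm d\Gamma(\Gamma_{J_i})\,\mathrm d\Gamma(\Gamma_{J_j})\leq16$. It vanishes on $\ker Q_I$ for every interval $I\supset J_i\cup J_j$, so it is at most $16Q_I$.

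For $j=i+d$ with $d\geq0$, we take $I=[x,x+2r(d+2))\cap\Lambda$ and average over the $r$ sites $x\in(\min J_i-r,\min J_i]$. These sets of sites are disjoint for different $i$. Hence

$$
M\leq C\sum_{d\geq0}(1+d)^{-6}\,q\big(2r(d+2)\big),
$$

and the lemma follows from (25). ∎

### 2.6 Proof of Proposition 4

*Proof of Proposition 4.* Let $0<\gamma\leq\beta\leq\beta_\tau\leq\tau\leq1/2$, and let $\kappa$ be small depending on these parameters. Put $a=\lfloor\gamma/\kappa\rfloor$ and assume $U\geq2\kappa/\gamma$. Then $U\geq1/a$ and $\kappa a\leq1/2$.

Lemmas 7 and 9 give

$$
m(6\tau/\kappa)\leq C\tau^2M,\qquad m(\beta/\kappa)\leq C\beta^2M,\qquad m(0)+X\leq m(a)+X\leq C\gamma^{2\alpha}M.
$$

Inserting these bounds into Lemmas 11 and 12, we find

$$
M\leq\left(C\tau^2+C_\tau\beta+C_{\tau,\beta}\gamma^{2\alpha}\right)M.
$$

Choose $\tau$, then $\beta$, and then $\gamma$, so that each term in the bracket is at most $1/6$. These choices depend only on $\lambda$, and they determine $\kappa_0$ and $C_*=2/\gamma$. We obtain (7), so $M=0$. ∎

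*Proof of the upper bound in Theorem 1.* Given $N$, set $\mu=\kappa^2=\varepsilon_{N+1}$. Then $\mu\geq\varepsilon_3$, and $\kappa\leq C\rho$ by Lemma 5(b). Proposition 4 therefore applies if $\rho_0$ is small and $C_{\rm U}$ is large.

It shows that the minimum of $E(N')-\mu N'$ over $N'$ is attained by a polarized state. Hence this minimum equals $\Omega=\sum_{j\leq N}(\varepsilon_j-\mu)$. The polarized Fermi sea with $N$ particles attains this value, so the given $N$ is itself a minimizer. By Proposition 4, all ground states of $H_N$ are polarized. ∎

## 3 Lower bound in Theorem 1

**Proposition 13 (Lower bound in Theorem 1).** *There is $C_{\rm L}>0$ such that for sufficiently large $L$, $3\leq N\leq L$ and $U\leq C_{\rm L}N/L$, we have $E(N)<\varepsilon_1+\dots+\varepsilon_N$. In particular, no ground state is polarized.*

*Proof.* Let $u_j$ be orthonormal eigenfunctions of $h$ with eigenvalues $\varepsilon_j$. As a trial state, fill $u_1,\dots,u_{N-1}$ with spin up and $u_1$ with spin down. By Lemma 5(a), the density of spin-up electrons is at most $C\sqrt{\varepsilon_N}$ at every site. With Lemma 5(b), we get

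$$
E(N)-\sum_{j\leq N}\varepsilon_j\leq\varepsilon_1-\varepsilon_N+CU\sqrt{\varepsilon_N}\leq-\tfrac14\varepsilon_N+CU\sqrt{\varepsilon_N}.
$$

Since $\sqrt{\varepsilon_N}\geq cN/L$, this is negative if $C_{\rm L}$ is small. ∎

The condition $3\leq N\leq\rho_0L$ forces $L$ to be large when $\rho_0$ is small. This completes the proof of Theorem 1.

## Appendix A. Some facts about the hopping matrix

For a function $f$ on $\mathbb Z$, define $z(y)=e^{-ik_0y}\big(f(y+1)-e^{-ik_0}f(y)\big)$. Then

$$
\nabla z(y):=z(y)-z(y-1)=e^{-ik_0y}Af(y).\tag{28}
$$

If $f$ is real, we also have

$$
|z(y)|^2=f(y)^2+f(y+1)^2-\lambda f(y)f(y+1)\geq\sin^2(k_0)\max\big(f(y)^2,f(y+1)^2\big).\tag{29}
$$

The operators $A$, $h$ and $\Gamma_J$ are real, so it suffices to prove the inequalities in Lemmas 2 and 5 for real $f$.

***Proof of Lemma 2.*** Fix $y\in\mathbb Z$. Write $f_{ij}=f(y+i,y+j)$ and $d_j=(A_1f)(y+1,y+j)=f_{0j}+f_{2j}-\lambda f_{1j}$. By the symmetry of $f$,

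$$
2\lambda f_{10}=d_2-d_0+\lambda d_1+f_{00}+\lambda^2f_{11}-f_{22}.
$$

Let $z_y$ be the function $z$ associated with $f(\cdot,y)$. Since $\lambda\neq0$, the identity above gives

$$
\sum_y|z_y(y)|^2\leq C\|A_1f\|^2+C\sum_yf(y,y)^2\leq Ca\langle f,H_2f\rangle.
$$

The discrete Hardy inequality, applied to $r\mapsto z_y(y+r)-z_y(y)$, yields

$$
\sum_{r\geq0}\frac{|z_y(y+r)|^2}{(a+r)^2}\leq8\|\nabla z_y\|^2+\frac4a|z_y(y)|^2.
$$

Summing over $y$ and using (28), (29) and the symmetry of $f$ proves (6). ∎

***Proof of Lemma 5.*** (a) We have $\|z\|_\infty^2\leq2\|z\|\|\nabla z\|\leq4\|f\|\|Af\|$, which gives the first bound by (29). For $f=\mathbf 1(h\leq E)\delta_y$ we have $f(y)=\|f\|^2$ and $\|Af\|\leq\sqrt E\|f\|$. This gives the second bound.

(b) Taking the trace in (a) gives $j\leq CL\sqrt{\varepsilon_j}$. For the upper bounds, use

$$
A(e^{ik_0y}\theta)=e^{ik_0y}\left[e^{ik_0}\nabla\theta(y+1)-e^{-ik_0}\nabla\theta(y)\right],\tag{30}
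$$

which has norm at most $2\|\nabla\theta\|$. Let

$$
p_m=\frac{\pi m}{L+1},\qquad\theta_m(y)=\sqrt{\frac2{L+1}}\,\sin(p_my),\qquad y\in\Lambda.
$$

Taking $\theta$ in the span of $\theta_1,\dots,\theta_j$ gives $\varepsilon_j\leq4p_j^2$. The lowest such mode on an interval of $R$ sites gives $g$.

Put $v=2\sin k_0$. The bracket in (30) equals $\cos k_0\,\Delta\theta(y)+i\sin k_0\,(\theta(y+1)-\theta(y-1))$, where $\Delta$ is the lattice Laplacian. Since $\|\Delta\theta_1\|^2_{\ell^2(\mathbb Z)}=\mathcal O(L^{-3})$, we get $\varepsilon_1\leq(1+o(1))v^2p_1^2$ as $L\to\infty$.

For $f$ supported in $\Lambda$, the function $z$ is supported in $\{0,\dots,L\}$. In the real span of the first three eigenfunctions of $h$, choose a normalized $f$ such that $z$ is orthogonal to the lowest Dirichlet mode of $\{0,\dots,L\}$. This is possible because it imposes two real linear conditions. By (29),

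$$
\|z\|^2=\frac{v^2}2-\frac\lambda2\langle f,Af\rangle\geq\frac{v^2}2-\sqrt{\varepsilon_3}.
$$

Therefore

$$
\varepsilon_3\geq\|\nabla z\|^2\geq4\sin^2\Big(\frac\pi{L+2}\Big)\|z\|^2\geq(2-o(1))v^2p_1^2.\tag{31}
$$

Hence $\varepsilon_1\leq\frac34\varepsilon_3$ for large $L$.

(c) The functions $e^{\pm ik_0y}$ span the solutions of $Au=0$ on $\mathbb Z$. For a real solution, $z$ is constant, so (29) gives $u(y)^2\leq Cr^{-1}\sum_Ju^2$. This is the first bound.

For the second, subtract from $f$ the solution that agrees with it at the first two sites of $J$. The function $z$ associated with the difference vanishes at the first site. By (28), $|z|^2\leq r\sum_J|Af|^2$ on $J$, and the bound follows from (29). ∎

We will use the elementary estimate

$$
\sum_{m=1}^n\sin^2(m\vartheta)\geq c\,n\min(1,n^2\vartheta^2),\qquad0\leq\vartheta\leq\pi/2.\tag{32}
$$

For $n\vartheta\geq\pi$ it follows by summing the geometric series. Otherwise, use $\sin u\geq2u/\pi$ in the terms with $m\leq\max(1,n/2)$.

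***Proof of Lemma 6.*** Recall that $L\geq c/\kappa$ is large.

(a) Let $m_0$ be the largest $m$ with $v^2p_m^2\leq2\mu/3$. By (31) and $\mu\geq\varepsilon_3$, we have $m_0\geq1$, and hence $c\kappa L\leq m_0\leq C\kappa L$. Define

$$
D=\sum_{m\leq m_0}|\theta_m\rangle\langle\theta_m|,\qquad\mathcal L=\sum_{m\leq m_0}v^2p_m^2|\theta_m\rangle\langle\theta_m|,
$$

and let $W$ be multiplication by $e^{ik_0y}$ or by $e^{-ik_0y}$. We first show that $Y=(1-\Pi_-)WD$ is small.

Let $f=Df$ be normalized, and extend it to $\mathbb Z$ by its sine series. We have $e(\pm k_0+p)=v^2p^2+\mathcal O(|p|^3)$, and the functions $e^{\pm ip_my}$ are orthogonal over a period $2(L+1)$. Thus $A^2Wf-W\mathcal Lf$ has norm at most $C\kappa^3$ on $\Lambda$.

The extension vanishes at $0$ and $L+1$, and its values at $-1$ and $L+2$ are at most $C\kappa^{3/2}$ in modulus. Consequently,

$$
hWf=W\mathcal Lf+\psi+\omega_1\delta_1+\omega_L\delta_L,\qquad\|\psi\|\leq C\kappa^3,\quad|\omega_1|,|\omega_L|\leq C\kappa^{3/2}.
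$$

Every $u$ supported in $\Lambda$ satisfies $Au(0)=u(1)$. So $\|h^{-1/2}\delta_1\|\leq1$, and the same holds for $\delta_L$. Applying $(1-\Pi_-)h^{-1}$ to the last display gives

$$
\|Y\|\leq\frac4{3\mu}\cdot\frac{2\mu}3\|Y\|+C\sqrt\kappa,
$$

so that $\|Y\|\leq C\sqrt\kappa$. By (30), we also have $\|h^{1/2}Y\|\leq\|h^{1/2}WD\|\leq C\kappa$. Lemma 5(a) then gives $\|Yf\|_\infty\leq C\kappa^{3/4}\|f\|$.

Now let $\xi=\xi_0\delta_x+\xi_1\delta_{x+1}$ be normalized. Since $\|D(\delta_{x+1}-\delta_x)\|\leq C\kappa^{3/2}$, we find

$$
\|\Pi_-\xi\|\geq\|DW^*\xi\|-\|Y^*\xi\|\geq|\xi_0+e^{\mp ik_0}\xi_1|\,\|D\delta_x\|-C\kappa^{3/4}.
$$

Because $\sin k_0\neq0$, one of the two signs gives $|\xi_0+e^{\mp ik_0}\xi_1|\geq c$. For $x\in\Lambda_\tau$, (32) gives $\|D\delta_x\|^2\geq c\tau^2\kappa$. This proves (a).

For (b) and (c), write $\hat\psi(k)=\sum_y\psi(y)e^{-iky}$. We claim that there is a constant $C_0$ such that

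$$
\|\Pi\psi\|^2\leq C\kappa\max_\pm\sup_{|p|\leq C_0}|\hat\psi(\pm k_0+\kappa p)|^2,\qquad\psi\in\ell^2(\Lambda).\tag{33}
$$

An eigenfunction of $h$ with eigenvalue $\varepsilon\leq2\mu$ solves a fourth-order recursion. It is therefore a combination of the four waves $e^{iky}$ with $2\cos k=\lambda\pm\sqrt\varepsilon$. Two of these wave numbers lie within $C_0\kappa$ of $k_0$, and the other two are their negatives. The two in each pair differ by at least $c\sqrt\varepsilon\geq c/L$.

Normalize the waves on $\Lambda$. Overlaps between waves from different pairs are $\mathcal O(1/L)$. Within a pair with difference $\vartheta$, the overlap $\omega$ satisfies

$$
1-|\omega|^2=\frac4{L^2}\sum_{m=1}^{L-1}(L-m)\sin^2(m\vartheta/2)\geq c,
$$

by (32). The Gram matrix of the four waves is thus bounded below, and the coefficient of each $e^{iky}$ in a normalized eigenfunction is at most $CL^{-1/2}$. Since $\operatorname{Tr}\Pi\leq C\kappa L$ by Lemma 5(a), we obtain (33).

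(b) The function $\psi=(1-\Gamma_J)\delta_y$ is supported in $J$ and satisfies $\hat\psi(\pm k_0)=0$. By Lemma 5(c), $\sum|\psi|\leq C$. Thus $|\hat\psi(\pm k_0+\kappa p)|\leq C\kappa r$ for $|p|\leq C_0$, and (33) applies.

(c) The Fourier transforms $\hat\phi(p)=\int\phi(u)e^{-ipu}\,\mathrm du$ of functions $\phi\in C_c^\infty(0,\tau)$ are dense in $C([-C_0,C_0])$. Indeed, a measure that annihilates them has an entire Fourier transform vanishing on $(0,\tau)$, so it is zero.

The functions $p\mapsto e^{-ip\xi}$ with $|\xi|\leq2\ell$ form a compact subset of $C([-C_0,C_0])$. Given $\zeta'>0$, a finite collection of functions $\phi$ therefore suffices to approximate each of them within $\zeta'$. Choose $\phi$ from this collection for $\xi=\kappa(y-x)$, and set

$$
\varphi(u)=2\kappa\cos\big(k_0(u-y)\big)\,\phi\big(\kappa(u-x)\big).
$$

Then $\|\varphi\|^2\leq C_{\tau,\ell,\zeta'}\kappa$.

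To compute $\hat\varphi(k)$ at $k=\pm k_0+\kappa p$, write the cosine as a sum of two exponentials. One gives a Riemann sum for $\hat\phi(p)$. The other contains the factor $e^{\mp2ik_0u}$ and is $\mathcal O(\kappa)$ by summation by parts. Hence

$$
\hat\varphi(k)-e^{-iky}=e^{\mp ik_0y-i\kappa px}\big(\hat\phi(p)-e^{-ip\xi}\big)+\mathcal O_{\tau,\ell,\zeta'}(\kappa).
$$

Taking $\zeta'$ to be a small multiple of $\zeta$, the claim follows from (33). The interval $(-\tau,0)$ is treated in the same way. ∎
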